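\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tq}{\tilde q}
\newcommand{\tr}{\tilde r}
\newcommand{\ta}{\tilde a}
\newcommand{\tb}{\tilde b}
\newcommand{\tk}{\tilde\kappa}
\def\norm#1{\left\Vert #1 \right\Vert}
\def\jbra#1{\langle #1 \rangle}

\begin{document}

\title[Sharp inhomogeneous Strichartz estimates]{Sharp inhomogeneous Strichartz estimates for the wave equation and their application to the damped wave equation}
\author{Claude}
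\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to boundary cases, all inhomogeneous Strichartz estimates for the wave equation in every dimension $d\ge4$. The range is strictly larger than the one that Foschi and Taggart derived from the argument of Keel--Tao. The new estimates come from the energy flux through light cones and a count of the wave packets that stay close to the source. As an application, we find the optimal derivative loss in the inhomogeneous Strichartz estimates of Inui and Inui--Wakasugi for the damped wave equation. We also show that the corresponding range is false for the Schr\"odinger equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

This paper concerns the equation
\begin{align*}
\left\{
\begin{array}{ll}
\partial_t^2u-\Delta u+\mu\partial_tu=F, & (t,x)\in(0,\infty)\times\R^d,\\
(u(0),\partial_tu(0))=(0,0), & x\in\R^d,
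\end{array}
\right.
\end{align*}
with $\mu=0$ or $\mu=1$. For $\mu=0$, the inhomogeneous Strichartz estimate is
\begin{align}\label{W}
\norm{\int_0^t\frac{\sin((t-s)|\nabla|)}{|\nabla|}F(s)ds}_{L^q_tL^r_x}
\lesssim\norm{|\nabla|^{\gamma-1}F}_{L^{\tq'}_tL^{\tr'}_x},
\end{align}
where scaling forces
\[
\gamma:=d\Big(1-\frac1r-\frac1{\tr}\Big)-\frac1q-\frac1{\tq}.
\]
Let $U(t):=e^{it|\nabla|}$ and let $P$ be the Littlewood--Paley projection to $|\xi|\sim1$. The frequency localized form of \eqref{W} is
\begin{align}\label{W1}
\norm{\int_{-\infty}^tU(t-s)PF(s)ds}_{L^q_tL^r_x}\lesssim\norm{F}_{L^{\tq'}_tL^{\tr'}_x}.
\end{align}

Keel and Tao \cite{KT} completed the proof of \eqref{W1} for wave admissible pairs $(q,r)$ and $(\tq,\tr)$. Admissibility is not necessary, as Harmse \cite{Ha} and Oberlin \cite{Ob} had already found in the case $q=r$, $\tq=\tr$. Non-admissible estimates are a basic tool for nonlinear problems with little regularity, for example in the local theory of energy critical equations in high dimensions \cite{Bu,IW}. The largest range known to us is the following.

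\begin{proposition}[Foschi \cite{Fo}, Taggart \cite{Tag}]\label{FT}
Let $d\ge2$, $1<q,\tq<\infty$, and $2<r,\tr<\infty$. Assume that
\[
\frac1q+\frac1{\tq}=\frac{d-1}2\Big(1-\frac1r-\frac1{\tr}\Big)\le1,\quad
\frac1q<(d-1)\Big(\frac12-\frac1r\Big),\quad
\frac1{\tq}<(d-1)\Big(\frac12-\frac1{\tr}\Big),
\]
and
\begin{align}\label{ratio}
\frac{d-3}r\le\frac{d-1}{\tr},\qquad\frac{d-3}{\tr}\le\frac{d-1}r.
\end{align}
If $1/q+1/\tq=1$, assume also that $q\le r$, $\tq\le\tr$, and that the inequalities \eqref{ratio} are strict. Then \eqref{W1} holds.
\end{proposition}

Vilela \cite{Vi} obtained the analogous result for the Schr\"odinger equation independently of \cite{Fo}, and some boundary cases are studied in \cite{BCL}. The condition \eqref{ratio} is empty for $d=2,3$. For $d\ge4$ it comes from the use of the endpoint Strichartz estimate. To our knowledge, it has remained open whether it is needed and what the true range of \eqref{W1} is.

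For $\mu=1$ the propagator is $\cD(t)=e^{-t/2}\sin(t\omega)/\omega$ with $\omega=\sqrt{-\Delta-1/4}$. Inui \cite{In}, and Inui and Wakasugi \cite{IW} in the wave endpoint case, proved
\begin{align}\label{DW}
\norm{\int_0^t\cD(t-s)F(s)ds}_{L^q_tL^r_x}\lesssim\norm{\jbra{\nabla}^{\sigma-1}F}_{L^{\tq'}_tL^{\tr'}_x}
\end{align}
for $q,\tq\ge2$ and $2\le r,\tr<\infty$, under the condition that
\begin{align}\label{heat}
\frac d2\Big(1-\frac1r-\frac1{\tr}\Big)>\frac1q+\frac1{\tq},
\quad\text{or equality holds and }1<\tq'<q<\infty.
\end{align}
Their exponent is $\sigma=g(q,r)+g(\tq,\tr)+\delta$. Here $g(q,r)=\max\{d(\frac12-\frac1r)-\frac1q,\frac{d+1}2(\frac12-\frac1r)\}$, and $\delta\ge0$ is given in \cite[Table 1]{IW}. Finding the best $\sigma$ amounts to finding the growth of the constant in \eqref{W1} on long time intervals when \eqref{W1} fails. We solve both problems, apart from boundary cases.

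\subsection{Main results}

From now on $d\ge4$, $1\le q,\tq\le\infty$, and $2\le r,\tr\le\infty$. We define
\begin{align*}
\kappa_0&:=\frac1q+\frac1{\tq}-\frac{d-1}2\Big(1-\frac1r-\frac1{\tr}\Big),&
\kappa_1&:=\frac1q+\frac{d-1}r-\frac{d-1}2,\\
\kappa_2&:=\frac1q+\frac1{2\tq}+\frac{2d-3}{2r}-\frac{d-1}2,&
\kappa_3&:=\frac1q+\frac1{\tq}+\frac{d-1}r-\frac d2,\\
\kappa_4&:=\frac1{\tq}+\frac{d-2}r-\frac{d-1}2,&
\kappa_5&:=\frac1q+\frac1{\tq}+\frac{d-3}r-\frac{d-1}2.
\end{align*}
Exchanging $(q,r)$ and $(\tq,\tr)$ gives $\tk_1,\dots,\tk_5$. Let $\kappa$ be the largest of these eleven numbers.

\begin{theorem}[Range of the inhomogeneous Strichartz estimates]\label{global}
\leavevmode
\begin{enumerate}
\item If \eqref{W1} holds, then $1/q+1/\tq\le1$, $\kappa_0\le0$, and $\kappa_j,\tk_j\le0$ for $1\le j\le4$.
\item Assume that $1/q+1/\tq\le1$ and $\kappa_j,\tk_j<0$ for $1\le j\le4$. Then \eqref{W1} holds in each of the following cases:
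\begin{enumerate}
\item $\kappa_0<0$;
\item $\kappa_0=0$, $1/q+1/\tq<1$, and $q,\tq<\infty$;
\item $\kappa_0=0$, $1/q+1/\tq=1$, $q\le r$, and $\tq\le\tr$.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
The conditions in Theorem \ref{global} (1) are necessary for \eqref{W}. If all of them hold strictly and $q,\tq<\infty$, then \eqref{W} holds.
\end{corollary}

\begin{remark}\label{rem}
Thus \eqref{ratio} is not necessary, but it cannot simply be dropped. When $\kappa_0=0$, the conditions $\kappa_2,\kappa_3,\kappa_4\le0$ read
\[
\frac{d-2}r-\frac{d-1}{\tr}\le\frac1{\tq},\qquad
\frac1r-\frac1{\tr}\le\frac1{d-1},\qquad
\frac{d-3}r-\frac{d-1}{\tr}\le\frac2q.
\]
The last two have the same form as necessary conditions found in \cite{Fo} for the Schr\"odinger equation on $\R^{d-1}$. As an example, take $q=\tq'=r\le\tr$ on the endpoint line $1/r+1/\tr=(d-3)/(d-1)$. Proposition \ref{FT} requires $r>2(d-2)/(d-3)$. By Theorem \ref{global}, the estimate holds for $r>2(d-1)/(d-2)$ and fails for $r<2(d-1)/(d-2)$.
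\end{remark}

\begin{remark}
By scaling and the Minkowski inequality, \eqref{W1} gives the Besov version of \eqref{W}, from $L^{\tq'}_t\dot B^{\gamma-1}_{\tr',m}$ to $L^q_t\dot B^0_{r,m}$, for $\tq'\le m\le q$. We do not decide the boundary cases that are not listed in Theorem \ref{global} (2).
\end{remark}

Theorem \ref{global} follows from a local result that covers all exponents. We set
\[
S_RF(t):=\int_0^RU(t-s)PF(s)ds,
\]
and let $A(R)$ be the norm of $S_R$ from $L^{\tq'}([0,R]:L^{\tr'})$ to $L^q([2R,3R]:L^r)$.

\begin{theorem}[Sharp local estimate]\label{local}
For all large $R$ and every $\varepsilon>0$,
\[
R^{\kappa}\lesssim A(R)\lesssim_\varepsilon R^{\kappa+\varepsilon}.
\]
If $r,\tr<\infty$ and $\kappa_0$ is strictly larger than the other ten numbers, then $A(R)\sim R^{\kappa_0}$.
\end{theorem}

For the damped wave equation this gives the following.

\begin{theorem}[Optimal derivative loss]\label{damped}
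Assume $1/q+1/\tq\le1$ and \eqref{heat}. Set $\sigma_*:=\gamma+\max\{\kappa,0\}$. Then \eqref{DW} holds for $\sigma>\sigma_*$ and fails for $\sigma<\sigma_*$.

Suppose in addition that $q,\tq\ge2$ and $r,\tr<\infty$. Then \eqref{DW} holds for $\sigma=\sigma_*$ if Theorem \ref{global} (2) applies, or if $\kappa_0$ is positive and strictly larger than the other ten numbers.
\end{theorem}

For instance, if $d=5$, $q=\tq=2$, $r=5/2$, and $\tr=10$, then $\kappa=\kappa_2$ and $\sigma_*=33/20$, while the exponent in \cite{In,IW} is $21/10$.

The proof has to use more than the energy and dispersive estimates. The Schr\"odinger group on $\R^{d-1}$ has the same decay rate as $U(t)P$, and we show in Appendix \ref{app} that Theorem \ref{global} is false for it. What we use is that the kernel of $U(t)P$ is concentrated on the light cone. Hence $u=S_RF$ is bounded pointwise by a positive superposition $H$ of thickened cones with vertices in the support of $F$, and
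\[
\iint|u|^4\lesssim\iint|u|^2H^2.
\]
We estimate the right-hand side by the energy flux of $u$ through these cones. This gives a gain for each wave packet of $u$ that spends little time near the source. A counting argument shows that the remaining packets carry little energy. Wave packets and $L^2$ estimates near cones were combined in the bilinear restriction theorems of Wolff \cite{Wo} and Tao \cite{Tao}, and our counting is a form of the bush argument of Bourgain \cite{Bo}.

\begin{notation}
We put
\[
n:=d-1\ge3.
\]
As usual, $p'$ is the exponent conjugate to $p$, and $\jbra{x}=(1+|x|^2)^{1/2}$. Implicit constants may depend on $d$, on the exponents, and on $\varepsilon$, but not on $R$. Fix a smooth, radial, radially nonincreasing function $\chi_0$ that equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge25/24$. Let $\chi(\xi)=\chi_0(\xi)-\chi_0(2\xi)$. The multipliers with symbols $\chi_0(\xi)$ and $\chi(\xi/N)$, $N\in2^{\Z}$, are denoted by $P_{\le1}$ and $P_N$, and $P=P_1$. By the Bernstein inequality,
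\begin{align}\label{crude}
\norm{U(t)P}_{L^{\tr'}\to L^r}\lesssim1,\qquad\text{and hence}\qquad A(R)\lesssim R^2\quad(R\ge1).
\end{align}
\end{notation}

Section \ref{sec2} contains the estimates for wave packets and light cones. We prove the upper bounds of Theorem \ref{local} in Section \ref{sec3} and the lower bound in Section \ref{sec4}. The other results are derived in Section \ref{sec5}. The appendix treats the Schr\"odinger equation.

\section{Wave packets and light cones}\label{sec2}

\subsection{Standard estimates}

Let $K(t,x)$ be the convolution kernel of $U(t)P$. The asymptotics of the Fourier transform of the surface measure of the sphere give, for $t\ge1$,
\begin{align}
\label{K1}
|K(t,x)|&\lesssim t^{-n/2}\jbra{t-|x|}^{-4},\\
\label{K2}
K(t,x)&=c_d|x|^{-n/2}\Big(\int_0^\infty e^{i\lambda(t-|x|)}\lambda^{n/2}\chi(\lambda)d\lambda+O(t^{-1})\Big)
\quad\text{if }|t-|x||\le\tfrac12,
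\end{align}
where $c_d\ne0$. We use the endpoint Strichartz estimate \cite{KT} in the dual form
\begin{align}\label{end}
\norm{\int U(-s)PF(s)ds}_{L^2}\lesssim\norm{F}_{L^2_tL^{2n/(n+2)}_x}.
\end{align}
Finally, let $\hat\varphi$ be supported in a sector of $\{1/4\le|\xi|\le4\}$ of angular width $O(\alpha)$. Then
\begin{align}\label{sector}
\norm{U(t)\varphi}_{L^2_tL^\infty_x}^2\lesssim\alpha^{n-2}\norm{\varphi}_{L^2}^2.
\end{align}
To see this, we may assume that $\alpha$ is small. Rescale the $n$ transversal frequency variables by $\alpha$. By stationary phase, the kernel of $U(t)$ composed with a smooth cutoff to the sector is $O(\alpha^n\jbra{\alpha^2t}^{-n/2})$. Since $n\ge3$, this has integral $O(\alpha^{n-2})$ in $t$, and the $TT^*$ argument gives \eqref{sector}.

\subsection{Wave packet decomposition}

Let $R$ be large. Take a real $\eta\in C_0^\infty((-1,1)^d)$ with $\sum_{k\in\Z^d}\eta(\xi-k)^2=1$. For $T=(p,v)\in R^{1/2}\Z^d\times R^{-1/2}\Z^d$, define $\psi_T$ by its unitary Fourier transform
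\[
\hat\psi_T(\xi):=(2\pi)^{-d/2}R^{d/4}e^{-ip\cdot\xi}\eta(R^{1/2}(\xi-v)).
\]
Expansion in Fourier series gives
\begin{align}\label{frame}
\varphi=\sum_T\jbra{\varphi,\psi_T}\psi_T,\quad
\sum_T|\jbra{\varphi,\psi_T}|^2=\norm{\varphi}_{L^2}^2,\quad
\Big\|\sum_Tc_T\psi_T\Big\|_{L^2}^2\le\sum_T|c_T|^2.
\end{align}
Only those $T$ with $1/3\le|v|\le3$ will occur. We call $v/|v|$ the direction of $T$. For $z=(s,y)\in[0,R]\times\R^d$ we set
\[
x_T(s):=p-s\frac v{|v|},\qquad\delta_T(z):=1+R^{-1/2}|y-x_T(s)|.
\]
Taylor expansion of $|\xi|$ at $v$ shows that, for $0\le s\le R$,
\begin{align}\label{packet}
U(s)\psi_T(y)=R^{-d/4}e^{iy\cdot v}\Psi_{T,s}\big(R^{-1/2}(y-x_T(s))\big),
\end{align}
where the $\Psi_{T,s}$ lie in a fixed bounded subset of the Schwartz space.

\begin{lemma}\label{bessel}
For $z=(s,y)\in[0,R]\times\R^d$,
\[
\int\Big|\sum_Tc_TU(s)\psi_T(x)\Big|^2\jbra{R^{-1/2}(x-y)}^{-2}dx\lesssim\sum_T|c_T|^2\delta_T(z)^{-2}.
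\]
\end{lemma}

\begin{proof}
Expand the square. By \eqref{packet} and integration by parts, the coefficient of $c_T\overline{c_{T'}}$ is bounded by a constant times
\[
\delta_T(z)^{-1}\delta_{T'}(z)^{-1}\jbra{R^{1/2}(v-v')}^{-d-1}\jbra{R^{-1/2}(x_T(s)-x_{T'}(s))}^{-d-1}.
\]
For fixed $v'$, the points $x_{T'}(s)$ form a translate of $R^{1/2}\Z^d$. Hence the Schur test applies.
\end{proof}

\subsection{Estimates on light cones}

\begin{lemma}\label{cone}
For $R\ge1$ and $\varphi\in L^2$,
\[
\int_0^{3R}\!\!\int\frac{|U(t)\varphi(x)|^2}{\jbra{t-|x|}^4}dxdt
\lesssim R\int\frac{|\varphi(x)|^2}{\jbra{R^{-1/2}x}^2}dx.
\]
\end{lemma}

\begin{proof}
We may assume that $\varphi\in C_0^\infty$. Write $\varphi=\varphi_0+\sum_jx_jg_j$, where
\[
\varphi_0=\frac{R\varphi}{R+|x|^2},\qquad g_j=\frac{x_j\varphi}{R+|x|^2}.
\]
Both $\norm{\varphi_0}_{L^2}$ and $R^{1/2}\norm{g_j}_{L^2}$ are at most $\|\jbra{R^{-1/2}x}^{-1}\varphi\|_{L^2}$. The conservation of the $L^2$ norm takes care of $\varphi_0$.

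Let $W_j=|\nabla|^{-1}U(t)g_j$. This is a free wave with $\norm{\partial_tW_j}_{L^2}=\norm{\nabla W_j}_{L^2}=\norm{g_j}_{L^2}$. Taking Fourier transforms, we find
\[
iU(t)(x_jg_j)=(x_j\partial_t+t\partial_j)W_j
=t\Big(\partial_j+\frac{x_j}{|x|}\partial_t\Big)W_j+(|x|-t)\frac{x_j}{|x|}\partial_tW_j.
\]
The last term contributes $O(R\norm{g_j}_{L^2}^2)$. For the first term we use the weighted energy identity (cf.\ \cite{Al})
\[
\frac d{dt}\int\arctan(t-|x|)\big(|\partial_tW_j|^2+|\nabla W_j|^2\big)dx
=\int\frac{|\nabla W_j+\frac x{|x|}\partial_tW_j|^2}{\jbra{t-|x|}^2}dx.
\]
It shows that this term contributes $O(R^2\norm{g_j}_{L^2}^2)$, as required.
\end{proof}

Let $\nu$ be a nonzero positive measure on $[0,R]\times\R^d$ such that
\begin{align}\label{nu}
\nu(I\times\R^d)\le|I|/R\quad\text{for every interval }I.
\end{align}
Later it will be a multiple of $|F|dyds$. We define
\begin{align}\label{Hw}
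H(t,x):=\int\frac{d\nu(s,y)}{\jbra{t-s-|x-y|}^4},\qquad
w_T:=\int\frac{d\nu(z)}{\delta_T(z)}\in(0,1].
\end{align}
The number $w_T$ measures how long the packet $T$ stays near the source.

\begin{lemma}\label{two}
Let $u(t)=\sum_Tc_TU(t)\psi_T$. Then
\[
\int_{2R}^{3R}\!\!\int|u|^2H^2dxdt\lesssim R\sum_T|c_T|^2w_T^2.
\]
\end{lemma}

\begin{proof}
For $z=(s,y)$, put $h_z(t,x)=\jbra{t-s-|x-y|}^{-4}\le1$. Fix $z,z'\in[0,R]\times\R^d$. Write $u=u_1+u_2$, where $u_1$ consists of the packets with $\delta_T(z)\ge\delta_T(z')$. Then
\[
|u|^2h_zh_{z'}\le2|u_1|^2h_z+2|u_2|^2h_{z'}.
\]
We apply Lemma \ref{cone} with vertex $z$ to $u_1$ and with vertex $z'$ to $u_2$. Together with Lemma \ref{bessel}, this yields
\[
\int_{2R}^{3R}\!\!\int|u|^2h_zh_{z'}dxdt
\lesssim R\sum_T\frac{|c_T|^2}{\max\{\delta_T(z),\delta_T(z')\}^2}
\le R\sum_T\frac{|c_T|^2}{\delta_T(z)\delta_T(z')}.
\]
Integrate with respect to $d\nu(z)d\nu(z')$.
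\end{proof}

\section{Upper bounds for the local estimate}\label{sec3}

\subsection{Packets that stay near the source}

The next lemma says that the packets with $w_T\sim1/\lambda$ obey \eqref{sector} almost as if their directions lay in one cap of size $\lambda R^{-1/2}$. It is important that the loss is a small power of $\lambda$ and not of $R$.

\begin{lemma}\label{slow}
Assume \eqref{nu}. For $\lambda\ge1$, let $\T_\lambda:=\{T:1/(2\lambda)<w_T\le1/\lambda\}$ and $u(s)=\sum_{T\in\T_\lambda}c_TU(s)\psi_T$. Then, for every $\varepsilon>0$,
\[
\int_0^R\norm{u(s)}_{L^\infty}^2ds\lesssim R^{1-n/2}\lambda^{n-2+\varepsilon}\sum_{T\in\T_\lambda}|c_T|^2.
\]
\end{lemma}

\begin{proof}
We may assume that the sum is finite.

{\bf Step 1. Decomposition.}
Let $D_0$ be the largest dyadic number not exceeding $1/(32\lambda)$. Consider the pairs of dyadic numbers $(D,\ell)$ with $D_0\le D\le1$ and $1\le\ell\le16\lambda$. Let $L\lesssim\log^2(2\lambda)$ be their number, and set $\Lambda:=8L\lambda$. For each $D$, divide $[0,R)$ into intervals $J$ of length $DR$, and let $J_D(s)$ be the one containing $s$. We define
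\[
J^*:=\{s':DR\le\operatorname{dist}(s',J)\le4DR\},\qquad
G(T,J,\ell):=\{z'\in J^*\times\R^d:\delta_T(z')\le\ell\}.
\]
We say that $T$ is \emph{heavy} for $(J,\ell)$ if $\nu(G(T,J,\ell))\ge\ell/\Lambda$.

Let $T\in\T_\lambda$ and $s\in[0,R)$. By \eqref{nu}, the points $z'=(s',y')$ with $|s'-s|<2D_0R$ contribute at most $1/(8\lambda)$ to $w_T$. So do the points with $\delta_T(z')>8\lambda$. Every other point satisfies $s'\in J_D(s)^*$ and $\ell/2<\delta_T(z')\le\ell$ for one of our pairs. Therefore
\[
\frac1{4\lambda}\le\sum_{(D,\ell)}\frac2\ell\,\nu(G(T,J_D(s),\ell)),
\]
and $T$ is heavy for $(J_D(s),\ell)$ for at least one pair $(D,\ell)$.

Order the pairs so that $D$ is nonincreasing, and assign $T$ to the first such pair. An interval $J$ determines the longer intervals that contain it. Hence the set of packets assigned to $(D,\ell)$ is the same for all $s$ in an interval $J$ of length $DR$. We denote this set by $\T(J,\ell)$ and the corresponding part of $u$ by $u_{J,\ell}$. Then $u(s)=\sum_{(D,\ell)}u_{J_D(s),\ell}(s)$, so that
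\[
\int_0^R\norm{u(s)}_{L^\infty}^2ds\le L\sum_{J,\ell}\int_J\norm{u_{J,\ell}(s)}_{L^\infty}^2ds.
\]

For fixed $D$ the sets $J^*$ have bounded overlap, and $\nu(\{\delta_T\le\ell\})\le\ell w_T\le\ell/\lambda$. Thus, for fixed $(D,\ell)$, each $T\in\T_\lambda$ is heavy for $O(L)$ intervals $J$. Since $\varepsilon$ is arbitrary, it suffices to prove
\begin{align}\label{goal}
\int_J\norm{u_{J,\ell}(s)}_{L^\infty}^2ds\lesssim R^{1-n/2}\Lambda^{n-2+d\varepsilon}M,\qquad M:=\sum_{T\in\T(J,\ell)}|c_T|^2.
\end{align}

{\bf Step 2. Counting directions.}
Fix $(J,\ell)$ with $|J|=DR$ and $\T(J,\ell)\ne\emptyset$. Since $\nu(J^*\times\R^d)\le6D$, we have
\begin{align}\label{lD}
1\le\ell/D\le6\Lambda.
\end{align}
Put $\alpha:=R^{-1/2}\ell/D$. Cut the unit sphere into caps by a grid of cubes of diameter $\alpha$. Let $z=(s,y)\in J\times\R^d$ and $k\ge1$. We say that a cap is \emph{$k$-close} to $z$ if it contains the direction of some $T\in\T(J,\ell)$ with $\delta_T(z)\le k$. We claim that
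\begin{align}\label{count}
\#\{\text{caps that are $k$-close to }z\}\lesssim k^dD\Lambda/\ell.
\end{align}
Choose one such $T$ for each of these caps. If $z'=(s',y')\in G(T,J,\ell)$, then $|s'-s|\ge DR$, and so
\[
\Big|\frac v{|v|}+\frac{y'-y}{s'-s}\Big|\le\frac{(k+\ell)R^{1/2}}{DR}\le2k\alpha.
\]
Hence each $z'$ belongs to $O(k^d)$ of the chosen sets $G(T,J,\ell)$. Each of these sets has measure at least $\ell/\Lambda$, and their union has measure at most $6D$. This proves \eqref{count}.

One cap contains the directions of $O(R^{1/2}(\ell/D)^n)$ frequencies $v$. For each $v$ there are $O(k^d)$ positions $p$ with $\delta_T(z)\le k$. From \eqref{lD} and \eqref{count} we obtain
\begin{align}\label{count2}
\#\{T\in\T(J,\ell):\delta_T(z)\le k\}\lesssim k^{2d}\Lambda^dR^{1/2}.
\end{align}

{\bf Step 3. Proof of \eqref{goal}.}
Write $u_{J,\ell}=\sum_\tau u_\tau$ according to the cap $\tau$ that contains the direction. The packets in the caps that are not $\Lambda^\varepsilon$-close to $z$ satisfy $\delta_T(z)>\Lambda^\varepsilon$. By \eqref{packet} and \eqref{count2}, for $m$ large depending on $\varepsilon$,
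\[
\sum_{T\in\T(J,\ell),\ \delta_T(z)>\Lambda^\varepsilon}|U(s)\psi_T(y)|^2
\lesssim R^{-d/2}R^{1/2}\Lambda^{d+\varepsilon(2d-m)}\le R^{-n/2}.
\]
We apply the Cauchy--Schwarz inequality to these packets, and separately to the sum over the close caps. By \eqref{count}, for every $s\in J$,
\[
\norm{u_{J,\ell}(s)}_{L^\infty}^2\lesssim\Lambda^{1+d\varepsilon}\frac D\ell\sum_\tau\norm{u_\tau(s)}_{L^\infty}^2+R^{-n/2}M.
\]
Since $\alpha\ge R^{-1/2}$, each $u_\tau$ has Fourier support in a sector of width $O(\alpha)$. By \eqref{sector} and \eqref{frame},
\[
\int_J\norm{u_{J,\ell}(s)}_{L^\infty}^2ds\lesssim R^{1-n/2}\big(\Lambda^{1+d\varepsilon}(\ell/D)^{n-3}+1\big)M.
\]
Now \eqref{goal} follows from \eqref{lD} and $n\ge3$.
\end{proof}

\subsection{The key estimate}

The exponents in the next proposition violate \eqref{ratio}.

\begin{proposition}\label{key}
Assume that
\[
2<r\le\min\{n,4\},\qquad\frac1q=\frac12-\frac1r,\qquad\tq'>r,\qquad\frac{n-r}r<\frac n{\tr}<\frac{n-2}r.
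\]
Then $A(R)\lesssim R^{\kappa_0}$.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$ with $(n-r+\varepsilon)/r<n/\tr$. Let $\Theta\subset[0,R]$ have measure $\theta R$. All space-time norms of $S_RF$ are taken over $[2R,3R]\times\R^d$.

{\bf Step 1.}
Suppose that $|F|\le1$, that $F(s)=0$ for $s\notin\Theta$, and that $\norm{F(s)}_{L^1}\le V$ for all $s$. Define $\rho>0$ by $V=R^{n/2}\rho^{-n}$. We show that
\begin{align}\label{restricted}
\norm{S_RF}_{L^q_tL^r_x}\lesssim\theta^{\frac1r}R^{1+\frac1q+\frac n{2r}}\rho^{-n}
\min\big\{\rho^{\frac{n-r+\varepsilon}r},\rho^{\frac{n-2}r}\big\}.
\end{align}
The measure $d\nu=(RV)^{-1}|F|dyds$ satisfies \eqref{nu}. Let $H$ and $w_T$ be given by \eqref{Hw}, and put
\[
B:=R^{1-n/2}V=R\rho^{-n},\qquad\varphi:=\int_0^RU(-s)PF(s)ds,\qquad u(t):=U(t)\varphi=S_RF(t).
\]
By \eqref{K1},
\begin{align}\label{pointwise}
|u(t,x)|\lesssim BH(t,x)\qquad(2R\le t\le3R).
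\end{align}
For $\lambda=1,2,4,\dots$ we set
\[
u_\lambda(t):=\sum_{T\in\T_\lambda}\jbra{\varphi,\psi_T}U(t)\psi_T,\qquad
M_\lambda:=\sum_{T\in\T_\lambda}|\jbra{\varphi,\psi_T}|^2,
\]
so that $u=\sum_\lambda u_\lambda$.

We have two bounds for $M_\lambda$. The endpoint estimate \eqref{end} gives
\[
M_\lambda\le\norm{\varphi}_{L^2}^2\lesssim\theta RV^{(n+2)/n}.
\]
On the other hand, by Lemma \ref{slow},
\[
M_\lambda=\int_0^R\jbra{PF(s),u_\lambda(s)}ds
\lesssim(\theta R)^{1/2}V\big(R^{1-n/2}\lambda^{n-2+\varepsilon}M_\lambda\big)^{1/2}.
\]
In terms of $B$ and $\rho$, these two bounds say that
\begin{align}\label{mass}
M_\lambda\lesssim\theta B^2R^{n/2}\min\{\rho^{n-2},\lambda^{n-2+\varepsilon}\}.
\end{align}

Let $\beta:=r/2-1\in(0,1]$, so that $q=r/\beta$. By the H\"older inequality, \eqref{frame}, and Lemma \ref{two},
\[
\|u_\lambda H^\beta\|_{L^{2/\beta}_tL^2_x}
\le\norm{u_\lambda}_{L^\infty_tL^2_x}^{1-\beta}\norm{u_\lambda H}_{L^2_{t,x}}^\beta
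\lesssim R^{\beta/2}\lambda^{-\beta}M_\lambda^{1/2}.
\]
From \eqref{pointwise} we have $|u|^{r/2}\lesssim B^\beta|u|H^\beta$. Therefore, by \eqref{mass},
\[
\norm{u}_{L^q_tL^r_x}^{r/2}=\big\||u|^{r/2}\big\|_{L^{2/\beta}_tL^2_x}
\lesssim\theta^{\frac12}B^{\frac r2}R^{\frac\beta2+\frac n4}\sum_\lambda\lambda^{-\beta}\min\{\rho^{n-2},\lambda^{n-2+\varepsilon}\}^{1/2}.
\]
The sum is always $O(\rho^{(n-2)/2})$. If $\rho\ge1$, we split it at $\lambda=\rho$ and use $r\le n$ to see that it is $O(\rho^{(n-r+\varepsilon)/2})$. This proves \eqref{restricted}.

{\bf Step 2.}
Suppose that $\norm{F(s)}_{L^{\tr'}}\le1$ for $s\in\Theta$ and $F(s)=0$ otherwise. For $h\in2^{\Z}$, let $F_h$ be the part of $F$ on which $h/2<|F|\le h$. Step 1 applies to $F_h/h$ with $V=(2/h)^{\tr'}$. Let $\rho_h$ be the corresponding value of $\rho$. Since $h=2R^{-n/(2\tr')}\rho_h^{n/\tr'}$, we get
\[
\norm{S_RF}_{L^q_tL^r_x}\lesssim\theta^{\frac1r}R^{\kappa_0+\frac1{\tq'}}
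\sum_h\rho_h^{-\frac n{\tr}}\min\big\{\rho_h^{\frac{n-r+\varepsilon}r},\rho_h^{\frac{n-2}r}\big\}
\lesssim\theta^{\frac1r}R^{\kappa_0+\frac1{\tq'}}.
\]
In the last step we used that the $\rho_h$ form a geometric progression with a fixed ratio.

{\bf Step 3.}
Let $F$ be arbitrary, normalized by $\norm{F}_{L^{\tq'}_tL^{\tr'}_x}=R^{1/\tq'}$. We apply Step 2 on the set where $\norm{F(s)}_{L^{\tr'}}\le1$, and on the sets where $2^{k-1}<\norm{F(s)}_{L^{\tr'}}\le2^k$, $k\ge1$. The latter have measure $O(2^{-k\tq'}R)$. Since $\tq'>r$, the series $\sum_k2^{k-k\tq'/r}$ converges, and the proposition follows.
\end{proof}

\subsection{Proof of the upper bounds in Theorem \ref{local}}

We write $(a,b,\ta,\tb)=(1/q,1/r,1/\tq,1/\tr)$. The following three facts will be used.

First, $A(R)$ is unchanged when $(a,b)$ and $(\ta,\tb)$ are exchanged. This follows from duality, the reflection $t\mapsto3R-t$, and complex conjugation. We may thus assume that $b\ge\tb$.

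Second, the bound $A(R)\lesssim R^{\kappa_0}$ is preserved under convex combinations, by the Riesz--Thorin theorem for mixed norms \cite{BP}. By the H\"older inequality, it is also preserved when $a$ or $\ta$ is increased.

Third, by the Bernstein inequality, $A(R)$ grows by at most a constant factor when $\tb$ is decreased.

By \eqref{K1}, the conservation of the $L^2$ norm, and \eqref{end}, the bound $A(R)\lesssim R^{\kappa_0}$ holds at
\[
O=(0,0,0,0),\qquad E=\Big(0,\frac12,0,\frac12\Big),\qquad C=\Big(0,\frac12,\frac12,\frac{n-2}{2n}\Big).
\]
Let $r_0:=\min\{n,4\}$. By Proposition \ref{key}, it also holds for small $\varepsilon>0$ at
\[
X_\varepsilon=\Big(\frac12-\frac1{r_0},\ \frac1{r_0},\ 1-\frac1{r_0}+\varepsilon,\ \frac1{r_0}-\frac1n+\varepsilon\Big).
\]
At $X_0$ it holds with the loss of an arbitrarily small power of $R$. Indeed, the third fact removes $\varepsilon$ from $\tb$, and interpolation with \eqref{crude} at $\ta=0$ removes it from $\ta$.

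Put $e:=(n-2)b-n\tb$. A direct computation gives
\begin{align}\label{diff}
\begin{aligned}
\kappa_1-\kappa_0&=\tfrac n2(b-\tb)-\ta,&\quad
2(\kappa_2-\kappa_0)&=e+b-\ta,\\
2(\kappa_3-\kappa_0)&=n(b-\tb)-1,&
\kappa_4-\kappa_0&=\tfrac e2-a,\\
2(\kappa_5-\kappa_0)&=(n-4)b-n\tb.
\end{aligned}
\end{align}
The same formulas with the pairs exchanged show that $\tk_j\le\kappa_0$ for all $j$, because $b\ge\tb$.

{\bf Case 1.} Assume $\kappa=\kappa_0$ and $e\le0$. Then $(0,b,\frac n2(b-\tb),\tb)$ is a convex combination of $O$, $E$, and $C$. Since $\kappa_1\le\kappa_0$, we have $\ta\ge\frac n2(b-\tb)$. Hence $A(R)\lesssim R^{\kappa_0}$.

{\bf Case 2.} Assume $\kappa=\kappa_0$ and $e>0$. Set
\[
\theta_1:=\frac e{1-2/r_0},\qquad\theta_2:=n(b-\tb)-\theta_1,\qquad\theta_3:=1-n(b-\tb).
\]
These numbers add up to $1$, and
\[
\theta_1X_0+\theta_2C+\theta_3O=(e/2,\ b,\ e+b,\ \tb).
\]
We have $\theta_1>0$ and $\theta_3=2(\kappa_0-\kappa_3)\ge0$. Also $\theta_2=2(\kappa_0-\kappa_5)\ge0$ if $n\ge4$, and $\theta_2=6\tb\ge0$ if $n=3$. Moreover, $a\ge e/2$ and $\ta\ge e+b$ by \eqref{diff}. Hence $A(R)\lesssim R^{\kappa_0+\varepsilon}$.

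If $\tb>0$ and $\kappa_0$ is the strict maximum, all these inequalities are strict. They then persist when $X_0$ is replaced by $X_\varepsilon$ and the $\theta_i$ are adjusted so as to keep $b$ and $\tb$ fixed. This gives $A(R)\lesssim R^{\kappa_0}$.

{\bf Case 3.} Assume $\kappa>\kappa_0$. The numbers $\kappa_1,\dots,\kappa_5$ do not depend on $\tb$, and by \eqref{diff} they do not exceed $\kappa_0$ when $\tb=b$. So we can increase $\tb$, keeping $\tb\le b$, until $\kappa_0$ reaches $\kappa$. Case 1 or Case 2 applies at the new point, and the third fact gives $A(R)\lesssim R^{\kappa+\varepsilon}$. \qed

\section{Lower bounds for the local estimate}\label{sec4}

We complete the proof of Theorem \ref{local}. By symmetry, it is enough to show $A(R)\gtrsim R^{\kappa_j}$ for $0\le j\le5$. We write $x=(x_1,x')=(x_1,x_2,x'')$.

\subsection{The Knapp example}

Let $\hat\varphi$ be a nonnegative bump function of height $1$ adapted to $\{|\xi_1-1|\le1/10,\ |\xi'|\le R^{-1/2}\}$. For $|t|\le3R$ and $1\le p\le\infty$, the $L^p$ norms of $U(t)\varphi$ and $U(t)P\varphi$ are comparable to $R^{-n/(2p')}$. If $F(s)=U(s)\varphi$, then $S_RF(t)=RU(t)P\varphi$. This gives $A(R)\gtrsim R^{\kappa_0}$.

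\subsection{Moving point sources}

Take a Schwartz function $\phi$ with $\hat\phi$ constant and nonzero on the support of $\chi$. Given $\Theta\subset[0,R]$ and a curve $\Gamma$, let $F(s,y)=1_\Theta(s)\phi(y-\Gamma(s))$. Then $\norm{F}_{L^{\tq'}_tL^{\tr'}_x}\sim|\Theta|^{1/\tq'}$ and, up to a constant factor,
\[
S_RF(t,x)=\int_\Theta K(t-s,x-\Gamma(s))ds.
\]
Put $Q(s):=(t-s)^2-|x-\Gamma(s)|^2$. By \eqref{K2}, there is $c_0>0$ with the following property. If $2R\le t\le3R$ and $|Q(s)|\le c_0R$ for all $s\in\Theta$, then the integrand has almost constant argument, and so
\[
|S_RF(t,x)|\gtrsim R^{-n/2}|\Theta|.
\]
Suppose that this happens for a set of times of measure $\gtrsim\tau$, and at each of these times for a set of $x$ of volume $\gtrsim V$. Then
\begin{align}\label{lower}
A(R)\gtrsim R^{-n/2}|\Theta|^{1/\tq}V^{1/r}\tau^{1/q}.
\end{align}
Below, $c>0$ is a small constant, and $\approx$ means that two numbers differ by at most $c$.

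{\bf A short pulse.}
Let $\Theta=[0,c]$ and $\Gamma=0$. We take $t\in[2R,3R]$ and $|x|\approx t$. Then $V=R^n$ and $\tau=R$, and \eqref{lower} gives $R^{\kappa_1}$.

{\bf A spacelike segment.}
Let $\Theta=[0,cR^{1/2}]$ and $\Gamma(s)=2se_1$. We have
\[
Q(s)=t^2-|x|^2+4s(x_1-t/2)-3s^2.
\]
We take $t\in[2R,3R]$, $|x|\approx t$, and $|x_1-t/2|\le R^{1/2}/2$. Then $V=R^{n-1/2}$ and $\tau=R$, and \eqref{lower} gives $R^{\kappa_2}$.

{\bf A spacelike line.}
Translate the previous source by $(s_0,2s_0e_1)$, where $s_0\in R^{1/2}\Z\cap[0,R/2]$, and add the translates with independent random signs. They have disjoint time supports, so the sum $F$ has norm $O(R^{1/\tq'})$. For $t\in[5R/2,3R]$, the translated target sets lie in the disjoint slabs $|x_1-t/2-3s_0/2|\le R^{1/2}/2$. Their union has volume $\gtrsim R^n$. On it, the expectation of $|S_RF|$ is $\gtrsim R^{(1-n)/2}$ by the Khintchine inequality. By the Minkowski inequality, some choice of signs gives
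\[
A(R)\gtrsim R^{\frac{1-n}2+\frac nr+\frac1q-\frac1{\tq'}}=R^{\kappa_3}.
\]

{\bf A hyperbola.}
Let $\Theta=[0,R]$ and $\Gamma(s)=((5R/2-s)^2-R^2)^{1/2}e_1$. Then $Q\equiv0$ when $t=5R/2$, $x_1=0$, and $|x'|=R$. We take $t\approx5R/2$, $x_1\approx0$, and $|x'|\approx R$. Then $V=R^{n-1}$ and $\tau=1$, and \eqref{lower} gives $R^{\kappa_4}$.

{\bf An ellipse.}
Let $\Theta=[0,R]$ and $\Gamma(s)=2se_1+(3R^2-3s^2)^{1/2}e_2$. We take $t\in[5R/2,3R]$ and
\[
x_1\approx t/2,\qquad x_2\approx0,\qquad|x''|\approx(3t^2/4-3R^2)^{1/2}.
\]
Again $Q\equiv0$ when these are equalities. Here $V=R^{n-2}$ and $\tau=R$, and \eqref{lower} gives $R^{\kappa_5}$. \qed

\section{Global estimates and the damped wave equation}\label{sec5}

\subsection{Proof of Theorem \ref{global}}

Let $S$ be the operator in \eqref{W1}. If it is bounded, then $A(R)\lesssim1$, and so $\kappa\le0$ by Theorem \ref{local}. Testing $S$ on sums of widely separated time translates of one function gives $\tq'\le q$. This proves (1).

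For (2) we follow the summation argument of \cite{KT,Fo}. The Whitney decomposition of $\{s<t\}$ gives
\[
S=S^{(0)}+\sum_{R=1,2,4,\dots}S^{(R)},\qquad S^{(R)}=\sum_{(I,J)}1_JS1_I.
\]
Here $S^{(0)}$ only involves $0<t-s\le2$. The last sum runs over the non-adjacent dyadic intervals $I<J$ of length $R$ whose parents are adjacent. After a translation, $I=[0,R]$ and $J$ is $[2R,3R]$ or $[3R,4R]$. Each interval occurs in a bounded number of pairs. Hence, whenever $\tq'\le q$,
\begin{align}\label{whitney}
\|S^{(0)}\|\lesssim1,\qquad\|S^{(R)}\|\lesssim A(R)+A(3R/2),
\end{align}
where the first bound follows from \eqref{crude} and the Young inequality.

The assumption $\kappa_1<0$ implies $r>2$. Thus
\[
\kappa_5=\Big(\frac1q+\frac1{\tq}-1\Big)-(n-2)\Big(\frac12-\frac1r\Big)<0,
\]
and in the same way $\tr>2$ and $\tk_5<0$. In case (a) we therefore have $\kappa<0$, and \eqref{whitney} is summable.

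In cases (b) and (c), $\kappa_0=0$ is the strict maxim-um. Also $r,\tr<\infty$, since $1/r+1/\tr\ge1-2/n\ge1/n$ and $|1/r-1/\tr|<1/n$. Consider the bilinear map
\[
(F,G)\mapsto\{\jbra{S^{(R)}F,G}\}_R.
\]
In case (b), we replace each of $1/q$ and $1/\tq$ by its value plus $h$ or minus $2h$, where $h>0$ is small. In case (c), we do this with $1/r$ and $1/\tr$ instead. This gives spaces $Y_0,Y_1$ for $F$ and $Z_0,Z_1$ for $G$. By Theorem \ref{local} and \eqref{whitney}, for some $h'>0$ the sequence is $O(R^{2h'})$ on $Y_0\times Z_0$, and it is $O(R^{-h'})$ on $Y_0\times Z_1$ and $Y_1\times Z_0$. Bilinear real interpolation (\cite[Exercise 3.13.5(b)]{BL}, \cite[Lemma 6.1]{KT}) shows that the map is bounded from
\[
(Y_0,Y_1)_{1/3,\tq'}\times(Z_0,Z_1)_{1/3,q'}\quad\text{to}\quad\ell^1,
\]
because $1/\tq'+1/q'\ge1$. In case (b) these spaces are $L^{\tq'}_tL^{\tr'}_x$ and $L^{q'}_tL^{r'}_x$. In case (c) they are $L^{\tq'}_tL^{\tr',\tq'}_x$ and $L^{q'}_tL^{r',q'}_x$, which contain the former since $\tq\le\tr$ and $q\le r$. This proves (2). \qed

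\subsection{Proof of Corollary \ref{cor}}

We use the identity
\begin{align}\label{sine}
e^{it\omega}=\frac{\sin((t+h)\omega)-e^{-ih\omega}\sin(t\omega)}{\sin(h\omega)}.
\end{align}
Take $\omega=|\xi|$ and $h=1$. The denominator does not vanish on the support of $\chi$. Hence \eqref{W} implies $A(R)\lesssim1$, and necessity follows as above.

Conversely, assume that all the conditions are strict and $q,\tq<\infty$. Let $S_N$ be the operator $S$ with $P$ replaced by $|\nabla|^{-\gamma}P_N$. Case (a) and scaling give
\[
\norm{S_N}_{L^{\tq_1'}_tL^{\tr'}_x\to L^{q_1}_tL^r_x}\lesssim N^{\frac1q+\frac1{\tq}-\frac1{q_1}-\frac1{\tq_1}},\qquad N\in2^{\Z},
\]
for $(q_1,\tq_1)$ near $(q,\tq)$. The interpolation used in case (b) shows that $\sum_NS_N$ is bounded from $L^{\tq'}_tL^{\tr'}_x$ to $L^q_tL^r_x$. Combining this with its complex conjugate, we obtain \eqref{W}. \qed

\subsection{Proof of Theorem \ref{damped}}

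Under \eqref{heat}, the low frequency part $\int_0^t\cD(t-s)P_{\le1}F(s)ds$ is bounded from $L^{\tq'}_tL^{\tr'}_x$ to $L^q_tL^r_x$ by \cite[Lemma 2.3]{In} (see also \cite[Lemma 2.1]{IW}). So we consider $N\ge2$. Write
\[
\omega(\xi)=\sqrt{|\xi|^2-1/4}=|\xi|+m(\xi).
\]
The symbol $m$ has order $-1$ for $|\xi|\ge3/4$. Hence, on functions of frequency $\sim N$, the multiplier $e^{itm}$ has norm $O(\jbra{t}^{d+1})$ on every $L^p$, uniformly in $N$.

Let $\kappa_+=\max\{\kappa,0\}$. By \eqref{whitney} and Theorem \ref{local}, the restriction of $S$ to a time interval of length $R\ge1$ has norm $O(R^{\kappa_++\varepsilon})$. Under the additional assumptions of the theorem we can take $\varepsilon=0$, by Theorem \ref{global} or by summing a geometric series.

Let $k,l\ge0$ be integers. For $s\in[l,l+1]$ and $t\in[l+k,l+k+1]$, we factor
\[
e^{-\frac{t-s}2}e^{\pm i(t-s)\omega}
=\big(e^{-\frac{t-l}2}e^{\pm i(t-l)m}\big)\,U(\pm(t-s))\,\big(e^{\frac{s-l}2}e^{\mp i(s-l)m}\big).
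\]
After rescaling by $N$, we see that the part of $\int_0^t\cD(t-s)P_NF(s)ds$ acting between these two intervals has norm $O(e^{-k/4}N^{\sigma_*-1+\varepsilon})$. Since $\tq'\le q$, the Young inequality for sequences yields
\[
\norm{\int_0^t\cD(t-s)P_NF(s)ds}_{L^q_tL^r_x}\lesssim N^{\sigma_*-1+\varepsilon}\norm{P_NF}_{L^{\tq'}_tL^{\tr'}_x}.
\]
For $\sigma>\sigma_*$ we sum in $N$ by the triangle inequality. When $\varepsilon=0$, $q,\tq\ge2$, and $r,\tr<\infty$, the Littlewood--Paley and Minkowski inequalities give \eqref{DW} with $\sigma=\sigma_*$.

Conversely, assume \eqref{DW}. Let $R\le N$ be large, and let $F$ be supported in $0\le s\le R/N$. We apply \eqref{DW} to the source $e^{-s/2}e^{ism}P_NF(s)$, and we use \eqref{sine} with $h=1/N$ for $t\in[2R/N,3R/N]$. All times involved are bounded, so we obtain
\[
\norm{\int_0^{R/N}U(t-s)P_NF(s)ds}_{L^q([2R/N,3R/N]:L^r)}\lesssim N^\sigma\norm{F}_{L^{\tq'}_tL^{\tr'}_x}.
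\]
By scaling, this means $N^\gamma A(R)\lesssim N^\sigma$. Letting $N\to\infty$ with $R$ fixed gives $\sigma\ge\gamma$. Taking $R=N$ gives $\sigma\ge\gamma+\kappa$ by Theorem \ref{local}. \qed

\appendix

\section{Failure of the same range for the Schr\"odinger equation}\label{app}

We show that if
\[
\norm{\int_0^te^{i(t-s)\Delta}F(s)ds}_{L^q_tL^r_x(\R^n)}\lesssim\norm{F}_{L^{\tq'}_tL^{\tr'}_x(\R^n)},
\]
then
\begin{align}\label{schr}
\frac{4n-2}r-\frac{4n}{\tr}\le3.
\end{align}
At $(1/r,1/\tr)=(\frac{n-1}{2n},\frac{n-3}{2n})$ the left-hand side equals $3+1/n$. Thus \eqref{schr} excludes some of the exponents in Remark \ref{rem} that are valid for the wave equation with $d=n+1$. The example is modeled on the train track sets of Katz and Tao \cite{KaT}.

After rescaling time, the kernel is a constant multiple of $t^{-n/2}e^{i|x|^2/t}$. Let $\rho$ be large and let $c$ be small. For $s_0\in\rho^{-1}\Z\cap[0,1/2]$, let $F_{s_0}$ be the indicator function of the set of $(s,y)$ with
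\[
s=s_0+j\rho^{-3/2}+\tau,\qquad|y-\rho(2j\rho^{-3/2}+\tau)e_1|\le c/\rho,
\]
where $j\in\Z\cap[0,c\rho^{1/2}]$ and $0\le\tau\le c\rho^{-3/2}$. This set has measure $\sim\rho^{-n-1}$.

Let $2\le t\le3$ and $|x|\le4\rho$, and put $\zeta=|x|/(t-s_0)$ and $\vartheta=x_1/|x|$. On the support of $F_{s_0}$, Taylor expansion gives
\[
\frac{|x-y|^2}{t-s}=\frac{|x|^2}{t-s_0}+j\rho^{-3/2}(\zeta-2\rho\vartheta)^2-4j\rho^{1/2}\vartheta^2+\tau\zeta(\zeta-2\rho\vartheta)+O(c).
\]
This phase is constant modulo $2\pi$, up to $O(c)$, provided that
\[
|\zeta-2\rho\vartheta|\le\rho^{1/2}\qquad\text{and}\qquad\operatorname{dist}(4\rho^{1/2}\vartheta^2,2\pi\Z)\le\rho^{-1/2}.
\]
In that case the solution with source $F_{s_0}$ has modulus $\gtrsim\rho^{-n-1}$ at $(t,x)$.

For fixed $t$, consider the points $x$ that satisfy the second condition and have $1/3\le\vartheta\le2/3$ and $t-1/2\le|x|/(2\rho\vartheta)\le t$. They form a set of volume $\sim\rho^{n-1/2}$. At each of them, the first condition holds for $\gtrsim\rho^{1/2}$ values of $s_0$.

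Now take $F=\sum\pm F_{s_0}$ with independent random signs. Its norm is $O(\rho^{-n/\tr'})$, and the Khintchine inequality gives
\[
\rho^{-n-1}\rho^{1/4}\rho^{(n-1/2)/r}\lesssim\rho^{-n/\tr'}.
\]
Letting $\rho\to\infty$, we obtain \eqref{schr}.

\begin{thebibliography}{99}

\bibitem{Al} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. \textbf{145} (2001), 597--618.

\bibitem{BP} A. Benedek and R. Panzone, \emph{The spaces $L^p$, with mixed norm}, Duke Math. J. \textbf{28} (1961), 301--324.

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation Spaces. An Introduction}, Springer, 1976.

\bibitem{BCL} N. Bez, J. Cunanan, and S. Lee, \emph{Inhomogeneous Strichartz estimates in some critical cases}, Proc. Amer. Math. Soc. \textbf{148} (2020), 639--652.

\bibitem{Bo} J. Bourgain, \emph{Besicovitch type maximal operators and applications to Fourier analysis}, Geom. Funct. Anal. \textbf{1} (1991), 147--187.

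\bibitem{Bu} A. Bulut, M. Czubak, D. Li, N. Pavlovi\'c, and X. Zhang, \emph{Stability and unconditional uniqueness of solutions for energy critical wave equations in high dimensions}, Comm. Partial Differential Equations \textbf{38} (2013), 575--607.

\bibitem{Fo} D. Foschi, \emph{Inhomogeneous Strichartz estimates}, J. Hyperbolic Differ. Equ. \textbf{2} (2005), 1--24.

\bibitem{Ha} J. Harmse, \emph{On Lebesgue space estimates for the wave equation}, Indiana Univ. Math. J. \textbf{39} (1990), 229--248.

\bibitem{In} T. Inui, \emph{The Strichartz estimates for the damped wave equation and the behavior of solutions for the energy critical nonlinear equation}, NoDEA Nonlinear Differential Equations Appl. \textbf{26} (2019).

\bibitem{IW} T. Inui and Y. Wakasugi, \emph{Endpoint Strichartz estimate for the damped wave equation and its application}, arXiv preprint, March 2019.

\bibitem{KaT} N. H. Katz and T. Tao, \emph{Some connections between Falconer's distance set conjecture and sets of Furstenburg type}, New York J. Math. \textbf{7} (2001), 149--187.

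\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998), 955--980.

\bibitem{Ob} D. M. Oberlin, \emph{Convolution estimates for some distributions with singularities on the light cone}, Duke Math. J. \textbf{59} (1989), 747--757.

\bibitem{Tag} R. J. Taggart, \emph{Inhomogeneous Strichartz estimates}, Forum Math. \textbf{22} (2010), 825--853.

\bibitem{Tao} T. Tao, \emph{Endpoint bilinear restriction theorems for the cone, and some sharp null form estimates}, Math. Z. \textbf{238} (2001), 215--268.

\bibitem{Vi} M. C. Vilela, \emph{Inhomogeneous Strichartz estimates for the Schr\"odinger equation}, Trans. Amer. Math. Soc. \textbf{359} (2007), 2123--2136.

\bibitem{Wo} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. (2) \textbf{153} (2001), 661--698.

\end{thebibliography}

\end{document}
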